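\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand\R{\mathbb{R}}
\newcommand\deff{\operatorname{def}}
\newcommand\inc{\operatorname{inc}}
\newcommand\osc{\operatorname*{osc}}
\newcommand\dist{\operatorname{dist}}
\newcommand\qq{\mathfrak{q}}

\begin{document}

\title{Compatibility with little regularity:\\ a sharp Nash--Kuiper theorem for hypersurfaces of every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how many derivatives, measured in $L^3$, a hypersurface needs before its metric constrains its shape. For a closed Riemannian manifold of any dimension $n\ge3$, every short immersion or embedding into $\R^{n+1}$ is a uniform limit of isometric ones of class $C^1\cap W^{1+s,3}$, for each $s<2/3$. The exponent does not depend on $n$ and is sharp: at $s=2/3$ the round sphere is rigid, and hyperbolic metrics have no isometric immersion, even locally. The construction rests on a folding theorem for Regge metrics, which gives piecewise affine isometries with small dihedral angles and uniformly nondegenerate cells in all dimensions.
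\end{abstract}

\noindent Keywords: isometric immersion, compatibility condition, Nash--Kuiper theorem, Regge metric, fractional Sobolev space, defect

\section{Introduction}
Let $w$ be a displacement field on a star-shaped domain in $\R^3$. Its linearized strain $E=\deff w$ satisfies the Saint-Venant condition $\inc E=0$ and determines $w$ up to a rigid body motion. Christiansen, Hu and Sande \cite{CHS} express both facts through path integral operators with
\[
\mathscr P_1\deff w=w+\mathrm{RM},\qquad \deff\mathscr P_1E+\mathscr P_2\inc E=E,
\]
where $\mathscr P_1$ is the Ces\`aro--Volterra integral. They end by asking for such a theory on manifolds and with little regularity. For the linear problem on Lipschitz domains, regularity turns out to be no obstacle: there are versions of these identities for square integrable strains \cite{CGM} and in Sobolev spaces of every order \cite{CH}.

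The geometrically nonlinear theory of thin bodies behaves differently. Let $(M,g)$ be a Riemannian manifold of dimension $n$. A map $u:M\to\R^{n+1}$ is free of strain, or isometric, if
\begin{equation}\label{iso}
\partial_iu\cdot\partial_ju=g_{ij}.
\end{equation}
The compatibility condition is now the Gauss equation for the second fundamental form,
\begin{equation}\label{gauss}
\mathrm{II}_{ik}\mathrm{II}_{jl}-\mathrm{II}_{il}\mathrm{II}_{jk}=R_{ijkl}.
\end{equation}
For $n\geq3$ and smooth $u$ it has two classical consequences:
\begin{itemize}
\item[(i)] rigidity: where $\mathrm{II}$ has rank at least three, $g$ determines it up to sign;
\item[(ii)] obstruction: many metrics, including the hyperbolic one, admit no local solution of \eqref{iso}.
\end{itemize}
Both are lost for maps of class $C^1$. By the theorem of Nash and Kuiper \cite{Nash,Kuiper}, every immersion that does not increase lengths is a uniform limit of $C^1$ solutions of \eqref{iso}. This raises two questions:
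\begin{itemize}
\item How regular can these flexible solutions be, and must their regularity deteriorate as $n$ grows?
\item Is there an exponent at which flexibility ends and compatibility takes over?
\end{itemize}
We answer both in the scale $W^{1+s,3}$. Flexibility holds for $s<2/3$ in every dimension, and it fails at $s=2/3$.

Earlier work on flexibility, beginning with Borisov, uses the spaces $C^{1,\alpha}$. On $n$-dimensional domains, Conti, De Lellis and Sz\'ekelyhidi \cite{CDS} reached $\alpha<1/(1+n+n^2)$, Cao, Hirsch and Inauen \cite{CHI} reached $\alpha<1/(1+n^2-n)$, and Inauen \cite{Inauen} reached $\alpha<1/(2n-1)$. All these exponents tend to zero with the dimension. For general metrics and $n\ge3$ we know of no better result in a Sobolev scale. The values $1/3$ and $1/2$ have both been proposed for the H\"older threshold; see \cite{Gromov,Inauen}.

In the other direction, positively curved surfaces are rigid for $\alpha>2/3$ by a theorem of Borisov, reproved in \cite{CDS} with the commutator estimate of \cite{CET}. Higher even dimensions are considered in \cite{BO}. The argument of \cite{CDS} is cubic in the differences of $Du$, which makes $L^3$ the natural scale, as it is for energy conservation in fluids. Accordingly, Li, Pakzad and Schikorra \cite{LPS} proved that flat surfaces of class $W^{5/3,3}$ are developable; see also \cite{NN} for the Gauss equation and rigidity in low Sobolev regularity. Our rigidity theorem adapts the commutator method to $n\ge3$. The main contribution is the matching flexibility theorem.

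The proof replaces most of Nash's corrugations by exact folds. At each step we approximate $g$ by a Regge metric \cite{Regge}, whose curvature is concentrated on defects of codimension two. We fold this metric isometrically, round the folds, and corrugate only in a thin neighbourhood of a set of codimension two. Piecewise affine isometries have been studied by Brehm \cite{Brehm}, Burago and Zalgaller \cite{BZ} and Krat \cite{Krat}, and the rounding is modelled on the ridge construction of Conti and Maggi \cite{CM}. What we need in addition is a folding with small angles and uniformly nondegenerate cells, on a graded mesh and in any dimension. We obtain it by viewing graphs as subsets of a space with an indefinite quadratic form, in the spirit of Minty \cite{Minty}, and by randomizing over the symmetry group of that form. The Lov\'asz local lemma then turns generic nondegeneracy into a uniform bound. It has been used for a similar purpose in mesh generation \cite{BDG}.

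Section \ref{sec:prelim} fixes notation and lists the results we quote. The main theorems are stated in Section \ref{sec:results}. Section \ref{sec:folding} contains the folding construction, and Section \ref{sec:derivation} derives the flexibility theorem from it. Section \ref{sec:critical} treats the critical exponent, and Section \ref{sec:conclusion} records what remains open.

\section{Notation and Preliminaries}\label{sec:prelim}
Except in Theorem \ref{thm:rigid} and its proof, $M$ is a closed connected smooth Riemannian manifold of dimension $n$. By Nash's smooth embedding theorem we regard it as a submanifold of some $\R^{\bar n}$. We write $\Pi=\Pi_x$ for the orthogonal projection onto $T_xM$. The derivative $Du$ of a Lipschitz map $u:M\to\R^{n+1}$ is an $(n+1)\times\bar n$ matrix with $Du=Du\,\Pi$. The map is \emph{short} if $Du^TDu\le\Pi$ and \emph{isometric} if $Du^TDu=\Pi$. In local coordinates we write $\nabla u$.

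Distances and balls $B(x,r)$ are intrinsic. Matrices carry the operator norm, and $\osc_BA$ is the essential diameter of the set of values of $A$ on $B$. For $0<s<1$, a $C^1$ map belongs to $W^{1+s,p}$ if
\[
\int_M\int_M\frac{|Du(x)-Du(y)|^p}{\dist(x,y)^{n+sp}}\,dy\,dx<\infty .
\]
If $\bar A=\langle A\rangle$ is the average of a matrix field with respect to a probability measure, then
\begin{equation}\label{cov}
\bar A^T\bar A=\langle A^TA\rangle-\langle(A-\bar A)^T(A-\bar A)\rangle .
\end{equation}
The last average, the covariance, lies between $0$ and $(\osc A)^2I$.

We use the following known results.
\begin{itemize}
\item \emph{Nash--Kuiper} \cite{Nash,Kuiper}. Every smooth short immersion (embedding) of $M$ into $\R^{n+1}$ is a uniform limit of $C^1$ isometric immersions (embeddings).
\item \emph{Kirszbraun.} A $1$-Lipschitz map from a subset of $\R^n$ to $\R^{n+1}$ has a $1$-Lipschitz extension to $\R^n$.
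\item \emph{Brehm} \cite{Brehm}; see also \cite{AT}. A $1$-Lipschitz map from a finite subset of a cube in $\R^n$ to $\R^{n+1}$ extends to a continuous map on the cube that is an affine isometry on each simplex of some finite triangulation.
\item \emph{Nash's decomposition} \cite{Nash}. Given a compact set of positive definite matrices, there are finitely many unit vectors $\xi_i$ and smooth functions $\alpha_i$ such that $B=\sum_i\alpha_i(B)^2\xi_i\xi_i^T$ for all $B$ in the set.
\item \emph{The local lemma} \cite[Chapter 5]{AS}. Suppose that each of finitely many events has probability at most $1/(e(\Delta+1))$ and is independent of the family of the others after at most $\Delta$ of them are removed. Then with positive probability none occurs.
\item \emph{Definable choice} \cite[Chapter 6]{vdD}. A semialgebraic relation has a semialgebraic section over its domain.
\end{itemize}
We also need the standard approximation by Regge metrics.

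\begin{lemma}\label{lem:regge}
For every small $H>0$ there is a simplicial complex $P\subset\R^{\bar n}$, whose $n$-simplices have diameter at most $H$ and inradius at least $cH$, such that the nearest point projection $\pi:P\to M$ is a bi-Lipschitz homeomorphism. On each $n$-simplex, the tangent plane is within $CH$ of the tangent plane of $M$, the derivative of $\pi$ is within $CH$ of the inclusion, and $\pi$ changes lengths by a factor $1+O(H^2)$. The constants depend only on $M$.
\end{lemma}
\begin{proof}
Fix a smooth triangulation $\Psi$ of $M$. Subdivide it edgewise, which produces only finitely many shapes \cite{EG}, and let $P$ be the image of the piecewise affine interpolant $\Psi_H$ of $\Psi$. The map $\Psi_H\circ\Psi^{-1}-\mathrm{id}$ has size $O(H^2)$ and Lipschitz constant $O(H)$. Hence $\pi\circ\Psi_H\circ\Psi^{-1}-\mathrm{id}$ has Lipschitz constant $O(H)$. So $\pi\circ\Psi_H\circ\Psi^{-1}$ is bi-Lipschitz, and it is onto by invariance of domain. At points of $P$ the ambient derivative of $\pi$ is $\Pi+O(H^2)$, and a unit vector tangent to $P$ has normal component $O(H)$. The estimates follow.
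\end{proof}

Let $\Sigma$ be the $(n-2)$-skeleton of $P$. With its intrinsic metric, $P\setminus\Sigma$ is flat. For small $c$, the ball $B(x,c\dist(x,\Sigma))$ lies in two adjacent simplices, which meet at an angle $\pi-O(H)$, and it is isometric to a Euclidean ball. Moreover,
\begin{equation}\label{hinge}
\int_P\dist(x,\Sigma)^{-q}\,dx\le C_qH^{-q}\qquad(0<q<2).
\end{equation}

\section{Main results: flexibility and rigidity in Sobolev spaces}\label{sec:results}

\subsection{Flexibility}
\begin{theorem}\label{thm:flex}
Let $M$ be a closed smooth Riemannian manifold of dimension $n\ge3$. Let $1<p<\infty$ and
\begin{equation}\label{range}
0<s<\min\Big\{\frac2p,\ \frac12+\frac1{2p}\Big\}.
\end{equation}
Then every $C^1$ isometric immersion $M\to\R^{n+1}$ is a limit in $C^1$ of isometric immersions of class $C^1\cap W^{1+s,p}$. Consequently, every smooth short immersion (embedding) is a uniform limit of isometric immersions (embeddings) of this class.
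\end{theorem}
\begin{proof}
See Section \ref{sec:derivation}.
\end{proof}
For $p=3$ both bounds in \eqref{range} equal $2/3$. For every $p<4$ the range contains exponents $s>1/2$.

\subsection{Rigidity}
\begin{theorem}\label{thm:rigid}
Let $M$ be a connected Riemannian manifold of dimension $n\ge3$, not necessarily complete, with constant sectional curvature $K\ne0$. If $u:M\to\R^{n+1}$ is isometric and of class $C^1\cap W^{5/3,3}_{\mathrm{loc}}$, then $K>0$, $u$ is smooth, and $u(M)$ lies in a sphere of radius $K^{-1/2}$.
\end{theorem}
\begin{proof}
See Section \ref{sec:critical}.
\end{proof}

The two theorems locate the threshold for both (i) and (ii).

\begin{corollary}
Let $0<s<1$.
\begin{itemize}
\item[(a)] For $n\ge3$, the unit sphere $S^n$ has an isometric embedding of class $C^1\cap W^{1+s,3}$ into $\R^{n+1}$ whose image is not a round sphere if and only if $s<2/3$. In that case the image can be placed in an arbitrarily small ball.
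\item[(b)] A closed orientable hyperbolic $3$-manifold has an isometric immersion of class $C^1\cap W^{1+s,3}$ into $\R^4$ if and only if $s<2/3$.
\end{itemize}
\end{corollary}
\begin{proof}
Necessity is Theorem \ref{thm:rigid}. For sufficiency, shrink a smooth embedding or immersion until it is short and apply Theorem \ref{thm:flex}. In (b) a smooth immersion exists by Hirsch's theorem, since the manifold is parallelizable.
\end{proof}

\begin{remark}
The proof of Theorem \ref{thm:flex} also covers $n=2$. The restriction $sp<2$ comes from the defects of codimension two, and $2sp<p+1$ comes from the folds. Neither depends on $n$.
\end{remark}

\section{Folding construction}\label{sec:folding}
This section turns a uniformly short map into a piecewise affine isometry, with cells of a prescribed size $h$. Constants in this section depend only on $n$.

\begin{proposition}\label{prop:fold}
There are $L,N\geq1$ and $\sigma_1>0$ with the following property. Let $X$ be a flat $n$-manifold, not necessarily complete, let $h:X\to(0,\infty)$ be continuous, let $\varphi:X\to\R^{n+1}$ be locally Lipschitz, and let $0<\sigma\le\sigma_1$. Suppose that each ball $B(x,Lh(x))$ is isometric to a Euclidean ball, and that on it
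\begin{equation}\label{hyp}
0.9\,h(x)\le h\le1.1\,h(x),\qquad (1-3\sigma^2)I\le\nabla\varphi^T\nabla\varphi\le(1-\tfrac12\sigma^2)I,\qquad\osc\nabla\varphi\le2\sigma .
\end{equation}
Then there are a continuous map $F:X\to\R^{n+1}$ and points $p_j$ such that, with $h_j=h(p_j)$:
\begin{itemize}
\item[(a)] the balls $B(p_j,h_j)$ cover $X$ with overlap at most $N$;
\item[(b)] each $B(p_j,2h_j)$ is covered by a complex of at most $N$ $n$-simplices, of diameter at most $Nh_j$ and inradius at least $h_j/N$, on each of which $F$ is an affine isometry;
\item[(c)] $|F-\varphi|\le N\sigma h$ and $|\nabla F-\nabla\varphi|\le N\sigma$.
\end{itemize}
\end{proposition}

The constant $L$ is fixed in Section \ref{sec:algorithm}, and $\sigma_1$ is chosen last.

\subsection{Short sets and null simplices}
Equip $\mathbb E=\R^n\times\R\times\R^n$ with the quadratic form
\[
\qq(\xi,v,w)=v^2+2\xi\cdot w .
\]
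Let $\mathcal G$ be the Lie group of affine maps of $\mathbb E$ whose linear part multiplies $\qq$ by a positive constant. A set is \emph{short} if $\qq(z-z')\le0$ for all its pairs of points. A simplex is \emph{null} if $\qq(z-z')=0$ for all its pairs of points. A graph over $\xi$ has null tangent planes exactly when
\[
\deff w+\tfrac12\nabla v\otimes\nabla v=0,
\]
that is, when its von K\'arm\'an strain vanishes.

In the coordinates $x=\xi-w/2$ and $y=(\xi+w/2,v)$ we have $\qq=|y|^2-|x|^2$. In \emph{any} coordinates in which $\qq$ is a positive multiple of $|y|^2-|x|^2$, short sets are graphs of $1$-Lipschitz maps, and null simplices are graphs of affine isometries. By Kirszbraun's theorem, the maximal short sets are exactly the short sets that are graphs over all of $\R^n$. For any point $z$, the function $\qq(z-\cdot)$ is affine on a null simplex. So a point that forms short pairs with the vertices of a null simplex does so with all its points.

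\begin{lemma}\label{lem:rule}
Let $\mathcal C\subset\mathbb E$ be a compact box. There is a Borel rule that assigns to each finite short list $Z\subset\mathbb E$ a finite complex $\mathfrak B(Z)$ of null simplices, given by a list of vertices and a combinatorial type, whose union is $S\cap\mathcal C$ for some maximal short set $S\supset Z$.
\end{lemma}
\begin{proof}
Apply Brehm's theorem on a cube containing the $x$-projections of $Z$ and $\mathcal C$. Precompose the result with the folding of $\R^n$ onto the cube by coordinatewise reflections. The graph $S$ of the composition is maximal short, and $S\cap\mathcal C$ is a compact polyhedron, which we triangulate by null simplices.

Once the length of $Z$ and the combinatorial types of the two triangulations are fixed, the requirements on the cube and the vertices are semialgebraic. There are countably many types. Use the first type for which a solution exists, and apply definable choice.
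\end{proof}

\subsection{Local coordinates}
Choose a maximal set of \emph{sites} $p_j\in X$ with $\dist(p_i,p_j)\ge\min\{h_i,h_j\}$ for $i\neq j$, and enumerate it. Every $x$ is at distance less than $\min\{h(x),h_j\}$ from some $p_j$. Together with a volume count this gives (a).

Use Euclidean coordinates on $B(p_j,Lh_j)$, centred at $p_j$. By \eqref{hyp} and \eqref{cov}, applied along segments,
\begin{equation}\label{chord}
(1-7\sigma^2)|x-x'|^2\le|\varphi(x)-\varphi(x')|^2\le(1-\tfrac12\sigma^2)|x-x'|^2 .
\end{equation}
Let $A$ be the matrix with columns $(\varphi(h_je_k)-\varphi(0))/h_j$. Polarizing \eqref{chord} gives $A^TA=I+O(\sigma^2)$. So $Q_j=A(A^TA)^{-1/2}$ is a linear isometry with $Q_j=A+O(\sigma^2)$. Polarizing once more, we get on the whole ball
\begin{equation}\label{frame}
|\nabla\varphi-Q_j|\le C\sigma,\qquad |Q_j^T(\varphi(x)-\varphi(0))-x|\le C\sigma^2\Big(h_j+\frac{|x|^2}{h_j}\Big).
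\end{equation}
Let $\nu_j$ be a unit normal to the range of $Q_j$. Write $y-\varphi(p_j)=Q_jy_T+y_\nu\nu_j$ and define $\beta_j:\R^n\times\R^{n+1}\to\mathbb E$ by
\begin{equation}\label{boost}
\beta_j(x,y)=(\xi,v,w)=\frac1{h_j}\Big(\frac{y_T+x}2,\ \frac{y_\nu}\sigma,\ \frac{y_T-x}{\sigma^2}\Big).
\end{equation}
This map takes the form $|y|^2-|x|^2$ on differences to $\sigma^2h_j^2\qq$. Accordingly, we call two nearby points of $X\times\R^{n+1}$ a short pair if $|y-y'|\le\dist(x,x')$.

\begin{lemma}\label{lem:transition}
The maps $\beta_j\beta_i^{-1}$ with $\dist(p_i,p_j)\le Lh_j/4$ lie in a compact set $\mathcal K\subset\mathcal G$ depending only on $n$ and $L$.
\end{lemma}
\begin{proof}
A simultaneous rotation of $x$ and $y_T$ acts orthogonally on $\mathbb E$, so we may assume that the two $x$-coordinates differ by a translation. Apply \eqref{frame} for the site $p_i$ at the points $p_j$ and $p_j+h_je_k$. This gives $Q_i^TQ_j=I+O(\sigma^2)$ and shows that $\beta_i(p_j,\varphi(p_j))$ is bounded. Also $Q_i^T\nu_j$ and $Q_j^T\nu_i$ are $O(\sigma)$, because $|Q_i-Q_j|\le C\sigma$. Substituting in \eqref{boost} shows that $\beta_j\beta_i^{-1}$ and its inverse have bounded coefficients.
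\end{proof}

Call $(x,y)$ \emph{$C$-close} if $e=y-\varphi(x)$ satisfies
\[
|e|\le C\sigma h(x),\qquad|Q_j^Te|\le C\sigma^2h(x)
\]
for some $j$ with $x\in B(p_j,h_j)$. Replacing $Q_j$ by a matrix at distance $O(\sigma)$ changes $C$ only by a bounded factor. A \emph{pin} at $p_i$ is a point $z_i=(x_i,y_i)$ with $|\beta_i(z_i)|\le1/10$.

\begin{lemma}\label{lem:close}
Suppose that every site carries a pin. There are $C_1$ and $K_0$, independent of $L$, such that the following hold.
\begin{itemize}
\item[(a)] Every pin is $C_1$-close. So is every point $(x,y)$ that forms short pairs with all pins over $B(x,8h(x))$.
\item[(b)] Two $C_1$-close points with $K_0h(x)\le\dist(x,x')\le Lh(x)/4$ form a short pair.
\end{itemize}
\end{lemma}
\begin{proof}
Pins are close by \eqref{frame} and \eqref{boost}. Put $h=h(x)$, $Q=Q_j$ and $e_i=y_i-\varphi(x_i)$. Expand the inequality
\[
|\varphi(x)-\varphi(x_i)+e-e_i|^2\le|x-x_i|^2,
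\]
using the lower bound in \eqref{chord} and $\varphi(x)-\varphi(x_i)=Q(x-x_i)+O(\sigma h)$. The result is
\[
|e|^2+2(x-x_i)\cdot Q^Te\le C\sigma h|e|+C\sigma^2h^2 .
\]
There is a pin within $2h$ of $x-5hQ^Te/|Q^Te|$; if $Q^Te=0$, take any direction. For this pin $(x-x_i)\cdot Q^Te\ge3h|Q^Te|$, and (a) follows.

For (b), let $R=|x-x'|$. Since $\varphi(x)-\varphi(x')=Q(x-x')+O(\sigma R)$, the upper bound in \eqref{chord} gives
\[
|y-y'|^2\le(1-\tfrac12\sigma^2)R^2+C\sigma^2hR+C\sigma^2h^2 .
\]
This is at most $R^2$ when $R\ge K_0h$.
\end{proof}

\subsection{The folding algorithm}\label{sec:algorithm}
By \eqref{frame}, there is $C_2$ such that $\beta_j$ maps all $C_1$-close points over $B(p_j,2h_j)$ into
\[
\mathcal C_0=\{|\xi|\le3,\ |v|\le C_2,\ |w|\le C_2\}.
\]
We use Lemma \ref{lem:rule} with $\mathcal C=[-4,4]^n\times[-C_2-1,C_2+1]^{n+1}$.

Put $K=2K_0+20\sqrt n$, and call $i$ a \emph{neighbour} of $j$ if $\dist(p_i,p_j)\le Kh_j$. A volume count bounds the number of neighbours. So we can colour the sites with $k_0=k_0(n)$ ordered colours, in such a way that distinct neighbours have different colours. Set $L=100K(k_0+1)$.

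Let $\mathcal U$ be a small compact neighbourhood of the identity in $\mathcal G$. Given any elements $\zeta_j\in\mathcal U$, define frames and pins by
\[
g_j=\beta_j^{-1}\zeta_j,\qquad z_j=g_j(0).
\]
We take $\mathcal U$ so small that the $z_j$ are indeed pins, that $\mathcal C_0\subset\zeta\mathcal C\subset\{|\xi|\le5\sqrt n\}$ for $\zeta\in\mathcal U$, and that $z_i,z_j$ form a short pair whenever $\dist(p_i,p_j)\le7Kh_j$. The last requirement can be met by Lemma \ref{lem:transition}. Indeed, for such $i\ne j$ the point $\beta_j(p_i,\varphi(p_i))$ is bounded, and \eqref{chord} shows that $\qq\le-2/5$ there.

Now go through the colours in order. For a site $j$, let $Z_j$ be the list of the pins of all its neighbours, followed by the vertices of $W_i$ for all neighbours $i$ of earlier colour. We order it by the enumeration of the sites, and set
\begin{equation}\label{algorithm}
W_j=g_j\,\mathfrak B(g_j^{-1}Z_j).
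\end{equation}
Since $x=h_j(\xi-\sigma^2w/2)$, the complex $W_j$ lies over $B(p_j,6\sqrt n\,h_j)$. We regard it as a subset of $X\times\R^{n+1}$.

\begin{lemma}\label{lem:consistent}
For every choice of the $\zeta_j$, all lists $Z_j$ are short, so \eqref{algorithm} is defined. The union of the $W_j$ is the graph of a map $F:X\to\R^{n+1}$ with $|F-\varphi|\le C_1\sigma h$, and $W_j$ contains the graph of $F$ over $B(p_j,2h_j)$.
\end{lemma}
\begin{proof}
We prove the following by induction over the colours. All pins and all points of the complexes already built are $C_1$-close, and any two of them with $\dist(x,x')\le5Kh(x)$ form a short pair. This holds for the pins.

Assume it holds before the colour of $j$ is treated. The list $Z_j$ lies over $B(p_j,2Kh_j)$, so it is short. Let $S_j\supset Z_j$ be the maximal short set that defines $W_j$. The list contains all pins over $B(x,8h(x))$ for every $x\in B(p_j,6\sqrt n\,h_j)$. By Lemma \ref{lem:close}(a), the points of $S_j$ over this ball are $C_1$-close.

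Let $z=(x,y)\in W_j$, and let $z'=(x',y')$ be a pin or a point of a complex $W_i$, $i\neq j$, of the same or an earlier colour. If $\dist(x,x')\ge K_0h(x)$, Lemma \ref{lem:close}(b) applies. Otherwise the site $i$ of $z'$ is a neighbour of $j$. Then either $z'$ is a pin in $Z_j$, or $i$ has an earlier colour and $z'$ lies in a null simplex with vertices in $Z_j$. In both cases $z,z'$ is a short pair. This completes the induction.

It follows that the union of the $W_j$ is the graph of a locally $1$-Lipschitz map. Being maximal, $S_j$ has a point over each $x\in B(p_j,2h_j)$. This point is $C_1$-close, so it lies in $\beta_j^{-1}\mathcal C_0\subset g_j\mathcal C$, and hence in $W_j$.
\end{proof}

\subsection{Uniform nondegeneracy}
So far we have no control of the number of simplices, their shapes or their slopes. We obtain it by choosing the $\zeta_j$ independently at random, according to normalized left Haar measure on $\mathcal U$.

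For a finite complex $W\subset\mathbb E$, let $\mathfrak c(W)$ be the least integer $k$ such that $W$ has at most $k$ simplices and the $\xi$-projection of each $n$-simplex has inradius at least $1/k$. If some $n$-simplex has a degenerate projection, put $\mathfrak c(W)=\infty$.

\begin{lemma}\label{lem:generic}
There is $N_0=N_0(n)$ such that the $\zeta_j$ can be chosen with $\mathfrak c(\beta_jW_j)\le N_0$ for all $j$.
\end{lemma}
\begin{proof}
The complex $W_j$ depends only on the frames of a set $I_j$ of sites within distance $2K(k_0+1)h_j$ of $p_j$. The size $m$ of $I_j$ is bounded. So there are only finitely many possibilities for its \emph{type}, meaning its order, colours, neighbour relation and distinguished site $j$.

Fix a type and put $\gamma_i=\beta_jg_i\in\mathcal G$ for $i\in I_j$. By \eqref{algorithm},
\[
\beta_jW_j=\mathcal W(\boldsymbol\gamma),\qquad\boldsymbol\gamma=(\gamma_i)_{i\in I_j},
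\]
where $\mathcal W$ is a Borel function that depends only on the type, and not on $X$, $h$, $\varphi$ or $\sigma$. It is defined on the Borel set $\mathcal D\subset\mathcal G^m$ where all the lists encountered are short. This set is invariant under simultaneous left multiplication, and
\begin{equation}\label{equiv}
\mathcal W(\gamma\boldsymbol\gamma)=\gamma\,\mathcal W(\boldsymbol\gamma)\qquad(\gamma\in\mathcal G).
\end{equation}

We claim that $\mathfrak c(\mathcal W)<\infty$ almost everywhere on $\mathcal D$, for the product Haar measure. Null $n$-planes through the origin are the graphs of linear isometries $\R^n\to\R^{n+1}$. The group $SO(n+1)$, and hence the identity component of $\mathcal G$, acts transitively on them. For a fixed null $n$-plane $V$, the set of $\gamma$ such that $\xi$ is singular on $\gamma V$ is therefore the zero set of an analytic function that does not vanish identically on any component of $\mathcal G$. So it has measure zero. By \eqref{equiv}, for each $\boldsymbol\gamma\in\mathcal D$ we have $\mathfrak c(\mathcal W(\gamma\boldsymbol\gamma))<\infty$ for almost every $\gamma$. Fubini's theorem and left invariance prove the claim.

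The set $\mathcal D'=\mathcal D\cap(\mathcal K\mathcal U)^m$ has finite measure. Given $\epsilon>0$, the claim and inner regularity provide a compact set $\mathcal D''\subset\mathcal D'$ on which $\mathfrak c(\mathcal W)$ is bounded and whose complement in $\mathcal D'$ has measure less than $\epsilon$.

Our random vector $\gamma_i=\beta_j\beta_i^{-1}\zeta_i$ takes values in $\mathcal D'$, by Lemmas \ref{lem:transition} and \ref{lem:consistent}. Its density is at most $|\mathcal U|^{-m}$. So the event $\{(\gamma_i)_{i\in I_j}\notin\mathcal D''\}$ has probability at most $\epsilon|\mathcal U|^{-m}$. It depends only on the $\zeta_i$ with $i\in I_j$, and $I_j$ meets a bounded number of the other sets $I_k$. For $\epsilon=\epsilon(n)$ small, the local lemma shows that any finite family of these events can be avoided. Their complements are closed in the compact space $\prod_j\mathcal U$, so all of them can be avoided at once.
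\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:fold}]
Choose the $\zeta_j$ as in Lemma \ref{lem:generic}. The complex $\beta_jW_j$ lies in the bounded set $\mathcal U\mathcal C$. So on each of its $n$-simplices, $v$ and $w$ are affine functions of $\xi$ with gradients at most $CN_0$. By \eqref{boost},
\[
x=h_j(\xi-\tfrac12\sigma^2w),\qquad y_T=h_j(\xi+\tfrac12\sigma^2w),\qquad y_\nu=h_j\sigma v .
\]
For $\sigma_1$ small, the $x$-projection of the simplex therefore has inradius at least $h_j/(2N_0)$, and $|\nabla F-Q_j|\le CN_0\sigma$ on it. The $x$-projection is injective on $W_j$, and the projected $n$-simplices cover $B(p_j,2h_j)$ by Lemma \ref{lem:consistent}. With \eqref{frame} this proves (b) and (c).
\end{proof}

\section{Derivation of the isometric immersions}\label{sec:derivation}

\subsection{One step of the iteration}
Let $u:M\to\R^{n+1}$ be Lipschitz and let $\ell:M\to(0,\infty)$ be $1$-Lipschitz. We call the pair $(u,\ell)$ \emph{$\sigma$-admissible} if
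\begin{equation}\label{adm}
(1-2\sigma^2)\Pi\le Du^TDu\le(1-\sigma^2)\Pi\quad\text{a.e.},\qquad\osc_{B(x,\ell(x))}Du\le\sigma\quad\text{for all }x .
\end{equation}

\begin{proposition}\label{prop:step}
Let $1<q<2$. There are $\theta_0\in(0,1/2)$ and $C_0$, depending only on $M$ and $q$, such that for each $\theta\in(0,\theta_0)$ there are $\gamma,\sigma_*>0$ and $C_\theta\ge1$ with the following property. If $\sigma\le\sigma_*$ and $(u,\ell)$ is $\sigma$-admissible with $\ell\le\gamma\sigma$, then there is a $\theta\sigma$-admissible pair $(u',\ell')$ with
\[
\ell'\le\theta\ell,\qquad\|u'-u\|_\infty+\|Du'-Du\|_\infty\le C_\theta\sigma,\qquad\int_M(\ell')^{-q}\le C_0\,\theta^{1-2q}\int_M\ell^{-q}.
\]
\end{proposition}

It is essential that $C_0$ does not depend on $\theta$. In the proof, $C$, $c$, $c_1$, $c_2$ and $\kappa$ depend only on $M$ and $q$. We choose $\gamma$ and $\sigma_*$ small after $\theta$, and write
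\[
\tau=\theta\sigma,\qquad\lambda^2=1-\tfrac32\tau^2,\qquad H=\gamma\sigma .
\]

\paragraph{Folding.}
Let $P$, $\pi$ and $\Sigma$ be as in Lemma \ref{lem:regge}, and put
\[
X=P\setminus\Sigma,\qquad\varphi=\lambda^{-1}u\circ\pi,\qquad h=\kappa\min\{\ell\circ\pi,\dist(\cdot,\Sigma)\}.
\]
For $\kappa$ small, $h$ is $1$-Lipschitz. The hypotheses of Proposition \ref{prop:fold} follow from \eqref{adm} and Lemma \ref{lem:regge}. Let $F$ be the resulting map, extended by $\varphi$ on $\Sigma$. By part (c), $F-\varphi$ is $C\sigma$-Lipschitz on $P$. By part (a), \eqref{hinge} and $\ell\le H$,
\begin{equation}\label{hsum}
\sum_jh_j^{n-q}\le C\int_Xh^{-q}\le C\int_M\ell^{-q}.
\end{equation}

For $x\in X$, let $r(x)$ be the supremum of the radii $t\le h(x)$ such that $F|_{B(x,t)}$ is affine on each side of some hyperplane. Put $r=0$ on $\Sigma$. Then $r$ is $1$-Lipschitz. Let $\Gamma$ be the set of points with $r>0$ near which $F$ is not affine; it is a totally geodesic hypersurface in $\{r>0\}$. Define
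\[
m=\theta r+\min\{r,\dist(\cdot,\Gamma)\},\qquad\text{so that}\quad\theta r\le m\le2r .
\]

Let $x\in B(p_j,h_j)$ lie in a simplex $T$ from part (b), and let $b_1\le b_2$ be its two smallest barycentric coordinates. The ball $B(x,cb_1h_j)$ lies in $T$. The ball $B(x,cb_2h_j)$ lies in the union of $T$ and at most one adjacent simplex. Hence $r\ge cb_2h_j$ and $m\ge c(\theta b_2+b_1)h_j$. Since $1<q<2$,
\[
\int_0^1\!\!\int_0^{b_2}(\theta b_2+b_1)^{-q}\,db_1\,db_2\le C\theta^{1-q},\qquad\int_0^1\!\!\int_0^{b_2}b_2^{-q}\,db_1\,db_2<\infty .
\]
Summing with \eqref{hsum}, we obtain
\begin{equation}\label{mint}
\int_Pm^{-q}\le C\theta^{1-q}\int_M\ell^{-q},\qquad\int_Pr^{-q}<\infty .
\end{equation}

\paragraph{Rounding the folds.}
Fix a smooth even function $f$ with $f(z)=|z|$ for $|z|\ge1/2$ and $\int_{-1}^1(f')^2=2$. To get one, smooth $|z|$ with slope at most one, and then add a suitable multiple of an even bump. Define
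\[
k(z)=\frac12\int_0^z\big(1-(f')^2\big)\,dt,\qquad l(z)=-\int_{-1}^z\big(k-tk'+f'(f-tf')\big)\,dt .
\]
Then $k$ is odd, and so is the second integrand. Hence $l$ is even, and $k$ and $l$ vanish for $|z|\ge1/2$.

A Whitney partition of unity gives a smooth function $\varrho$ on $\{r>0\}$, comparable to $r$, with $|\nabla^i\varrho|\le C_ir^{1-i}$. Near a point of $\Gamma$, choose Euclidean coordinates $(t,y)\in\R^{n-1}\times\R$ and a Euclidean frame of $\R^{n+1}$ in which
\[
F(t,y)=\big(t,\ y\sqrt{1-\mu^2},\ \mu|y|\big),\qquad0<\mu\le C\sigma .
\]
Put $\omega(t)=c_1\theta\varrho(t,0)$ and $z=y/\omega$. On the strip $|y|<\omega(t)$ define
\begin{equation}\label{round}
G(t,y)=\big(t+\mu^2\omega\nabla\omega\,l(z),\ \ y\sqrt{1-\mu^2}+\mu^2\omega\,k(z),\ \ \mu\omega f(z)\big),
\end{equation}
and put $G=F$ outside the strips. The formula does not depend on the choice of coordinates. For $c_1$ small, normal segments from different points of $\Gamma$ are disjoint. Indeed, if two met, both base points would lie in a ball where $F$ has a single fold. So $G$ is well defined, and it is smooth on $\{r>0\}$.

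Differentiating \eqref{round} gives
\begin{align*}
\partial_yG&=\big(\mu^2\nabla\omega\,l',\ \ \sqrt{1-\mu^2}+\mu^2k',\ \ \mu f'\big),\\
\partial_aG&=\big(e_a+\mu^2[\partial_a(\omega\nabla\omega)\,l-\partial_a\omega\nabla\omega\,zl'],\ \ \mu^2\partial_a\omega\,(k-zk'),\ \ \mu\,\partial_a\omega\,(f-zf')\big).
\end{align*}
By the definitions of $k$ and $l$,
\begin{align*}
|\partial_yG|^2&=1+\mu^2\big(2k'+(f')^2-1\big)+O(\mu^4)=1+O(\mu^4),\\
\partial_aG\cdot\partial_yG&=\mu^2\partial_a\omega\,\big(l'+k-zk'+f'(f-zf')\big)+O(\mu^4)=O(\mu^4),\\
\partial_aG\cdot\partial_bG&=\delta_{ab}+O\big(\mu^2(|\nabla\omega|^2+\omega|\nabla^2\omega|)+\mu^4\big)=\delta_{ab}+O(c_1^2\tau^2+\sigma^4).
\end{align*}
Thus the two path integrals $k$ and $l$ remove the normal components of the strain, and only a small tangential part remains. Fix $c_1$ so that the term $O(c_1^2\tau^2)$ is at most $\tau^2/40$.

We also have $|G-F|\le C\sigma r$ and $|\nabla G-\nabla F|\le C\sigma$. On the strips, $|\nabla^2G|\le C\sigma/\omega\le C\sigma/m$. Elsewhere in $\{r>0\}$, $\nabla^2G=0$.

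Set $U=\lambda\,G\circ\pi^{-1}$, and regard $r$ and $m$ as functions on $M$, with Lipschitz constants at most $2$ and $4$. By Lemma \ref{lem:regge}, the transfer to $M$ adds $O(H^2)$ to the metric error and $O(H)$ to oscillations. So for $\gamma$ and $\sigma_*$ small, and a small constant $c_2\le1/10$,
\begin{gather}
|U-u|+|DU-Du|\le C\sigma,\qquad|DU^TDU-\lambda^2\Pi|\le\tau^2/20,\label{U1}\\
\osc_{B(x,4c_2\theta m(x))}DU\le\tau/10\qquad\text{if }r(x)>0.\label{U2}
\end{gather}

\paragraph{Repair near the defects.}
It remains to modify $U$ near $\{r=0\}$. Let $0<\rho\le\min\ell$ be a parameter that will be chosen last. We write $C_*$ for constants that may depend on all other data, but not on $\rho$. Choose smooth cutoffs $\chi$ and $\tilde\chi$ with values in $[0,1]$ and $i$th derivatives $O(\rho^{-i})$. We require $\chi=1$ on $\{r\le\rho\}$ and $\chi=0$ on $\{r\ge2\rho\}$, and $\tilde\chi=1$ on $\{r\le4\rho\}$.

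Let $U_\epsilon$ be the mollification of $U$ through the exponential map at scale $\epsilon=\epsilon_0\rho$, and put
\[
U_0=U+\tilde\chi(U_\epsilon-U).
\]
Up to an error $C\epsilon_0$, the matrix $DU_0(x)$ is an average of $DU$ over $B(x,\epsilon)$. We fix $\epsilon_0\le c_2\theta^2$, independent of $\rho$, so that this error and its effect on the metric are at most $\tau^2/20$.

The oscillation of $DU$ on $B(x,\epsilon)$ is at most $C\sigma$, by \eqref{adm} and \eqref{U1}. It is at most $\tau/10$ if $r(x)\ge\rho$, by \eqref{U2}. So \eqref{cov} and \eqref{U1} show that $B=(1-\frac54\tau^2)\Pi-DU_0^TDU_0$ satisfies
\begin{equation}\label{B}
\tfrac18\tau^2\Pi\le B\le C\sigma^2\Pi\quad\text{on }M,\qquad B\le\tfrac38\tau^2\Pi\quad\text{on }\{r\ge\rho\}.
\end{equation}
On $\{r<4\rho\}$, the $i$th derivatives of $DU_0$ and $B$ are at most $C_*\rho^{-i}$.

Apply Nash's decomposition to $\sigma^{-2}B+I-\Pi$, which ranges in a compact set depending only on $\theta$ and $M$. Using also a fixed partition of unity by squares, subordinate to orientable charts, we get
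\[
\chi^2B=\sum_{i=1}^Ja_i^2\,(\Pi\xi_i)(\Pi\xi_i)^T .
\]
Here the $\xi_i\in\R^{\bar n}$ are constant unit vectors, $J\le C_\theta$ and $|a_i|\le C_\theta\sigma$. Each $a_i$ is supported in $\{r\le2\rho\}$ and in one chart, and its derivatives of order $j$ are at most $C_*\rho^{-j}$.

We add these terms one at a time by the usual corrugation
\[
U_i=U_{i-1}+\frac1{\Lambda_i}\Big(\sqrt2\,a_i\,\nu\sin(\Lambda_i\xi_i\cdot x)-\frac{a_i^2}4\,\eta\sin(2\Lambda_i\xi_i\cdot x)\Big).
\]
Here $\nu$ is a unit normal to $U_{i-1}$, and $\eta$ is the tangent vector with $DU_{i-1}^T\eta=\Pi\xi_i$. Since $2\cos^2t-\cos2t=1$,
\[
DU_i^TDU_i=DU_{i-1}^TDU_{i-1}+a_i^2(\Pi\xi_i)(\Pi\xi_i)^T+O\Big(a_i^4+\frac{C_*}{\Lambda_i\rho}\Big).
\]
Choose the products $\Lambda_i\rho$ successively large and independent of $\rho$. This preserves the bounds $C_*\rho^{-j}$ for the derivatives of $DU_i$ on $\{r<4\rho\}$. For $\sigma_*$ small, the total error is at most $\tau^2/8$.

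The map $u'=U_J$ satisfies $|u'-u|+|Du'-Du|\le C_\theta\sigma$. Its metric is within $\tau^2/8$ of
\[
(1-\tfrac54\tau^2)\Pi-(1-\chi^2)B .
\]
By \eqref{B}, this gives the first condition in \eqref{adm} with $\tau$ in place of $\sigma$. Moreover, $u'=U_0$ on $\{r>2\rho\}$, and $Du'$ has derivative at most $C_*/\rho$ on $\{r<4\rho\}$.

\paragraph{The new length scale.}
With this last constant $C_*$, put $\delta=\min\{\theta,\sigma/C_*\}$ and
\[
\ell'=c_2\theta\big(\delta\rho+\min\{m,(r-3\rho)_+\}\big).
\]
This function is positive and $1$-Lipschitz, and $\ell'\le\theta\ell$.

If $r(x)\le3\rho$, then $B(x,\ell'(x))\subset\{r<4\rho\}$, and the oscillation of $Du'$ on this ball is at most $2C_*c_2\theta\delta\le\tau$. If $r(x)>3\rho$, the ball lies in $\{r>2\rho\}$, and $\ell'(x)+\epsilon\le3c_2\theta m(x)$. The values of $Du'$ on it are then within $\tau^2/20$ of the convex hull of the values of $DU$ on the ball in \eqref{U2}. So the oscillation is again at most $\tau$. Hence $(u',\ell')$ is $\tau$-admissible.

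Finally, $\ell'\ge c_2\theta m/4$ on $\{r\ge6\rho\}$, so
\[
\int_M(\ell')^{-q}\le C\theta^{-q}\int_Mm^{-q}+(c_2\theta\delta)^{-q}\,\rho^{-q}\,|\{r<6\rho\}| .
\]
The last term tends to zero with $\rho$, because $r^{-q}$ is integrable and $\delta$ does not depend on $\rho$. For $\rho$ small, \eqref{mint} completes the proof of Proposition \ref{prop:step}.\qed

\subsection{Proof of Theorem \ref{thm:flex}}
Increasing $s$ within the range \eqref{range}, we may assume that $q=sp$ satisfies $1<q<2$ and $2q<p+1$. Fix $\theta<\theta_0$ so small that
\[
C_0\,\theta^{p+1-2q}<1 .
\]
Let $\bar u$ be a $C^1$ isometric immersion and let $\sigma_0\le\sigma_*$. Put $u_0=(1-\frac32\sigma_0^2)^{1/2}\bar u$. Since $D\bar u$ is uniformly continuous, $(u_0,\ell_0)$ is $\sigma_0$-admissible for a small constant $\ell_0\le\gamma\sigma_0$.

Proposition \ref{prop:step} gives $\sigma_k$-admissible pairs $(u_k,\ell_k)$, with $\sigma_k=\theta^k\sigma_0$ and $\ell_k\le\gamma\sigma_k$. The maps $u_k$ converge in $W^{1,\infty}$ to a map $u$ with $Du^TDu=\Pi$, and $\|Du-Du_k\|_\infty\le2C_\theta\sigma_k$. Therefore
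\[
\osc_{B(x,\ell_k(x))}Du\le5C_\theta\sigma_k\qquad\text{for all $x$ and $k$}.
\]
In particular $u$ is of class $C^1$.

Split the inner integral in the Sobolev seminorm into the region $\dist(x,y)\ge\ell_0$ and the shells $\ell_{k+1}(x)\le\dist(x,y)<\ell_k(x)$. With constants that may now depend on all the data,
\[
\int_M\int_M\frac{|Du(x)-Du(y)|^p}{\dist(x,y)^{n+q}}\,dy\,dx\le C\ell_0^{-q}+C\sum_{k\ge0}\sigma_k^p\int_M\ell_{k+1}^{-q}\le C+C\sum_{k\ge0}\big(C_0\theta^{p+1-2q}\big)^k<\infty .
\]
Thus $u\in W^{1+s,p}$. As $\sigma_0\to0$, the map $u$ tends to $\bar u$ in $C^1$. Embeddings of a closed manifold form an open set in $C^1$, so the last assertion of the theorem follows from the Nash--Kuiper theorem.\qed

\section{The critical exponent}\label{sec:critical}
In this section we prove Theorem \ref{thm:rigid}. The point is that at $s=2/3$ the Gauss equation may be multiplied by nonlinear functions of $\nabla u$.

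Work in a small coordinate ball, with all integrals taken over compact subsets. Let $A=\nabla u$, let $u_\epsilon$ be a mollification of $u$, and put $A_\epsilon=\nabla u_\epsilon$ and $g_\epsilon=A_\epsilon^TA_\epsilon$. The function
\[
D_\epsilon(x)=\Big(\epsilon^{-n}\int_{|z|\le\epsilon}|A(x+z)-A(x)|^3\,dz\Big)^{1/3}
\]
is bounded, and $\int D_\epsilon^3=o(\epsilon^2)$ because $A\in W^{2/3,3}$. Differentiating the mollifier and using \eqref{cov}, we find as in \cite{CET,CDS} that
\[
|\nabla A_\epsilon|\le CD_\epsilon/\epsilon,\qquad|\nabla(g_\epsilon-g)|\le C(D_\epsilon^2/\epsilon+\epsilon).
\]
Consequently,
\begin{equation}\label{comm}
\int|\nabla(g_\epsilon-g)|\,\big(1+|\nabla A_\epsilon|+|\nabla g_\epsilon|\big)\longrightarrow0 .
\end{equation}

Let $\nu_\epsilon$ and $\nu$ be the unit normals of $u_\epsilon$ and $u$. They are given by the same smooth function of $A_\epsilon$ and of $A$. For fixed $\alpha,\beta\in\R^{n+1}$, the Gauss equation \eqref{gauss} for $u_\epsilon$ reads
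\[
d(\alpha\cdot\nu_\epsilon)\wedge d(\beta\cdot\nu_\epsilon)=\tfrac12R^{ij}{}_{kl}(g_\epsilon)\,(\alpha\cdot\partial_iu_\epsilon)(\beta\cdot\partial_ju_\epsilon)\,dx^k\wedge dx^l .
\]
Multiply it by $\alpha\cdot\nu_\epsilon$ and pair it with a test form. The curvature is a sum of terms $a(g_\epsilon)\nabla^2g_\epsilon$ and $b(g_\epsilon)\nabla g_\epsilon\nabla g_\epsilon$, with $a$ and $b$ smooth. Write $g_\epsilon=g+(g_\epsilon-g)$ in the differentiated factors, and integrate by parts once in the term containing $\nabla^2(g_\epsilon-g)$. Every term with a derivative of $g_\epsilon-g$ then tends to zero by \eqref{comm}. The remaining terms converge because $A_\epsilon\to A$ uniformly. Since $g$ has constant curvature,
\[
(\alpha\cdot\nu_\epsilon)\,d(\alpha\cdot\nu_\epsilon)\wedge d(\beta\cdot\nu_\epsilon)\longrightarrow K\,(\alpha\cdot\nu)\,d(\alpha\cdot u)\wedge d(\beta\cdot u)
\]
in distributions. The left side is closed and $K\ne0$, so
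\begin{equation}\label{closed}
d\big[(\alpha\cdot\nu)\,d(\alpha\cdot u)\wedge d(\beta\cdot u)\big]=0 .
\end{equation}

After a rotation, $y=(u^1,\dots,u^n)$ is a local $C^1$ coordinate system, and the hypersurface is a graph over $y$. A continuous closed form remains closed under a $C^1$ change of coordinates. Put $\nu'=(\nu^1,\dots,\nu^n)$. For $\alpha,\beta\in\R^n$, equation \eqref{closed} becomes
\[
d(\alpha\cdot\nu')\wedge d(\alpha\cdot y)\wedge d(\beta\cdot y)=0 .
\]
As $\beta$ is arbitrary and $n\ge3$, it follows that $d(\alpha\cdot\nu')\wedge d(\alpha\cdot y)=0$ for all $\alpha$. Hence $\partial_j\nu^i=f\delta_{ij}$ for some distribution $f$. For $i\ne j$ we have $\partial_jf=\partial_i\partial_j\nu^i=0$, so $f$ is constant.

Thus $\nu'$ is affine in $y$, and the graph is smooth. The map $u$ is a $C^1$ isometry between smooth manifolds, so it is smooth by the Myers--Steenrod theorem. The form $d\nu-f\,du$ takes values in the tangent space and its first $n$ components vanish, so $d\nu=f\,du$. Now \eqref{gauss} gives $K=f^2$, so $K>0$. The centre $u-\nu/f$ is locally constant and does not depend on the sign of $\nu$. Since $M$ is connected, the theorem follows.\qed

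\section{Conclusion}\label{sec:conclusion}
In the linear theory, strain determines displacement however rough the fields are. For hypersurfaces the corresponding statement has a regularity threshold. We have shown that in the scale $W^{1+s,3}$ this threshold is $s=2/3$, in every dimension $n\ge3$. Below it, every metric is as flexible as in the $C^1$ theory. At the threshold, the round sphere is rigid and hyperbolic metrics are obstructed.

The new ingredient is Proposition \ref{prop:fold}. Its proof needs no explicit crease pattern. It uses only an extension theorem, the symmetry group of the von K\'arm\'an strain, and the fact that each local construction is almost surely nondegenerate.

Our results do not decide the H\"older threshold. The solutions concentrate their irregularity on small sets, and the range $s<2/p$ shrinks to zero as $p\to\infty$. We also make no claim that \eqref{range} is optimal for $p\ne3$, and the Besov endpoint $Du\in B^{2/3}_{3,\infty}$ is not covered by either theorem.

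\end{document}
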